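# Full dimensional KAM tori at thermal equilibrium and non-ergodicity of the Gibbs measure for nonlinear Schrödinger equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Hartree equation and the fourth order cubic Schrödinger equation on the circle, both with a convolution potential $V$. For every coupling constant and almost every $V$, we prove that KAM tori carry positive Gibbs measure. At weak coupling they carry most of it, for most $V$. Consequently the Gibbs measure is not ergodic, even after conditioning on mass and momentum. For the Hartree equation we obtain full dimensional tori with $I_n\sim|n|^{-C}$ for every $C\ge2$, where $C=2$ is the decay at thermal equilibrium.

## 1. Introduction and main results

Two old questions about Hamiltonian PDEs on the circle point in opposite directions. The first is due to Kuksin [16, Problem 7.1]:

*Do invariant tori of full dimension survive when their actions decay only like a power, $I_n\sim|n|^{-C}$?*

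The second goes back to Lebowitz–Rose–Speer [17] and Bourgain (see the discussion in [18]):

*Is the Gibbs measure ergodic once the obvious conserved quantities are fixed?*

For second order Schrödinger equations the questions meet at $C=2$, the decay of a Gibbs-typical datum. Bourgain [10] constructed tori with $I_n\sim e^{-\sqrt{|n|}}$ for the quintic equation, and Cong [11] reached $I_n\sim e^{-\ln^\sigma|n|}$, $\sigma>2$. We reach the thermal decay, and answer the second question negatively, for the equations
$$iu_t-u_{xx}+V*u+\epsilon\,(w*|u|^2)u=0,\qquad x\in\mathbb T,\tag{1.1}$$
$$iu_t+u_{xxxx}+V*u+\epsilon|u|^2u=0,\qquad x\in\mathbb T.\tag{1.2}$$

Here $V*$ and $w*$ multiply the $n$-th Fourier coefficient by $V_n$ and $w_n$. As in [10, 11], the $V_n$ are independent and uniform on $[0,1]$; their law is $\mathbb P$. We assume
$$w_n=w_{-n}\in\mathbb R,\qquad|w_n|\le\langle n\rangle^{-2},\qquad\langle n\rangle=\max\{1,|n|\}.$$
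This includes the attractive and the repulsive Schrödinger–Poisson equation.

Put $\nu=1$ for (1.1). Put $\nu=2$ and $w_n\equiv1$ for (1.2). With $\lambda_n=n^{2\nu}+V_n$, the Fourier coefficients of $u$ solve $\dot q_n=i\,\partial H/\partial\bar q_n$, where
$$H=\sum_n\lambda_n|q_n|^2+H_4,\qquad H_4=\frac\epsilon2\sum_dw_d\Big|\sum_jq_{j+d}\bar q_j\Big|^2.$$
The nonlinearity is locally Lipschitz on the phase space $\mathfrak H=H^{\nu-1}(\mathbb T)$. We write $I_n=|q_n|^2$ for the actions, $\mathcal M=\sum I_n$ for the mass and $\mathcal P=\lim_{N}\sum_{|n|\le N}nI_n$ for the momentum.

Let $\mu_0$ be the law of $q_n=g_n(1+n^{2\nu})^{-1/2}$, where the $g_n$ are independent standard complex Gaussians. The Gibbs measure is
$$d\mu=Z^{-1}\mathbf 1_{\{\mathcal M\le K\}}\,e^{-\sum V_nI_n-H_4}\,d\mu_0 .$$
The cutoff $K>0$ is fixed, and $K=\infty$ is allowed if all $w_d\ge0$. For the construction and invariance of such measures see [9, 17]; invariance is not used below. Almost surely $\mathcal M$ and $\mathcal P$ are finite and $H$ is infinite.

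We call $q^0$ a *KAM datum* if there are a compact torus $\mathcal T=\{z:|z_n|=|\zeta_n|\ \forall n\}\subset\mathfrak H$, rationally independent frequencies $\omega_n$, and a continuous injection $U:\mathcal T\to\mathfrak H$ such that the solution issued from $q^0$ satisfies
$$q(t)=U(e^{i\omega t}\zeta)\quad(t\in\mathbb R),\qquad\sup_{n,\,z\in\mathcal T}\langle n\rangle^{\nu+\frac1{40}}|U_n(z)-z_n|<\infty.\tag{1.3}$$
Such a solution is almost periodic and is dense in the invariant torus $\mathcal E=U(\mathcal T)$. The torus is full dimensional if no $\zeta_n$ vanishes.

Our main result is the following. Here $c>0$ is an absolute constant.

**Theorem 1.1.** *For (1.1) and for (1.2), there is a Borel set $\mathcal G=\mathcal G(V,\epsilon)$ of KAM data with these properties.*

*(1) For every $\epsilon>0$ and almost every $V$, one has $\mu(\mathcal G)>0$.*

*(2) If $\epsilon$ is small, then $\mu(\mathcal G)\ge1-\epsilon^c$ for a set of $V$ of probability at least $1-\epsilon^c$.*

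*(3) For a set of values of $(\mathcal M,\mathcal P)$ of $\mu$-probability at least $\mu(\mathcal G)$, the conditioned Gibbs measure is not ergodic: some open invariant set has conditional measure strictly between $0$ and $1$.*

It follows from a statement about each individual datum.

**Theorem 1.2.** *There is an absolute constant $\theta>0$ with the following property. Let $\alpha\ge\nu-\theta$, $0<\epsilon<\epsilon_*(\alpha)$ and $|q^0_n|\le\langle n\rangle^{-\alpha}$ for all $n$. Then, for a set of $V$ of probability at least $1-\epsilon^c$, $q^0$ is a KAM datum and*
$$|U_n(z)-z_n|\le\epsilon^c\langle n\rangle^{-\alpha-\frac1{20}},\qquad|\omega_n-\lambda_n|\le\epsilon^c.$$
*These pairs $(q^0,V)$ may be taken to form a Borel set. In particular, $q_n^0=\langle n\rangle^{-\alpha}$ gives a full dimensional invariant torus on which*
$$\tfrac14\langle n\rangle^{-2\alpha}\le I_n\le4\langle n\rangle^{-2\alpha}\qquad\text{for all }n.$$

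**Remark 1.1.** By scaling, small $\epsilon$ is the same as low temperature. Theorem 1.2 answers Kuksin's question for (1.1) for every $C\ge2$, and slightly below. For Gibbs-typical data, (1.3) gives $\zeta_n\neq0$ on a set of $n$ of density one; we do not claim this for all $n$.

Almost periodic solutions of Schrödinger equations with external parameters were constructed in [20, 10, 12, 6, 11], all with decay faster than every power. Biasco–Massetti–Procesi [7] reached Sobolev regularity for tori built on a sparse set of modes. Bernier–Grébert–Robert [3] and Bernier–Procesi [4] removed the parameters, with very rapidly decaying amplitudes. Tong–Li [21] designed a Diophantine potential for which polynomially decaying tori of the quintic equation do not persist. This is consistent with our statements, which concern most potentials.

The closest result to Theorem 1.1 is that of Biasco–Corsi–Gentile–Procesi [5], who showed that most small Gevrey data are almost periodic for most $V$. Gevrey data form a null set for $\mu$. On the Gibbs side, Bambusi–Maiocchi–Turri [2] proved that the actions of the defocusing NLS are nearly conserved, with large probability, for long finite times. For the integrable cubic equation all solutions are almost periodic [13]. We know of no earlier result in which KAM tori have positive Gibbs measure for an equation not known to be integrable.

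The proof has two parts.

First, we impose no Diophantine condition, and measure a perturbation by the sum of the $p$-th powers of its terms, with $p<\frac12$. A divisor is below $\gamma$ with probability $O(\gamma)$. The terms with such divisors therefore have total size about $\gamma^{1/p}\ll\gamma^2$, which pays for the two divisors of a KAM step. Fractional moments come from Aizenman–Molchanov [1], and are used in [21] for one normal form step. Sorting terms by the size of their divisors, scale by scale, is in the spirit of Imbrie [14]. The variables $J_n=I_n-\xi_n$ are Bourgain's [10].

Second, at thermal decay the nonlinearity of (1.1) has infinite norm, because $\sum I_n^p=\infty$. We remove all strongly non-resonant terms by one convergent transformation, using weights of the kind introduced in [8]; see [3] for another regularizing normal form. An exact cancellation at second order makes the remainder almost summable over the modes. Both parts use reversibility in place of the symplectic structure.

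Finally, we say what is not proved. We do not treat the second order equation with a local nonlinearity, cubic or quintic, for which Lemma 5.1 fails with our exponents. We also make no claim about linear stability.

## 2. The Norm of the Vector Field

The small constant $\theta\le\frac1{40}$ is fixed in Section 4.3. Put
$$p=\tfrac12-\theta,\qquad\kappa=\tfrac1{25},\qquad b=\tfrac\kappa3,\qquad a_n=100\langle n\rangle^{-\alpha},\qquad A_n=a_n^p.$$
Constants $C$ may depend on $\alpha$ and $\theta$. A *coefficient* is a uniform limit of polynomials in $V$ on a closed polydisc $\mathcal O\subset\mathbb C^{\mathbb Z}$, and $|\cdot|$ denotes its supremum there. It is *real* if it is real for real $V$. We treat $z_n$ and $\bar z_n$ as independent variables.

Let $0<\varrho<1$, and let $\xi_n$ be real coefficients with $|\xi_n|\le a_n^2/100$. Set $J_n=z_n\bar z_n-\xi_n$ and $\vartheta_n=\frac12\min\{1,\varrho\langle n\rangle^b\}$. For $0\le\sigma\le3$ define
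$$r_\sigma(z_n)=r_\sigma(\bar z_n)=e^\sigma A_n,\qquad r_\sigma(J_n)=e^{2\sigma}A_n^2\vartheta_n,$$
and extend $r_\sigma$ multiplicatively to monomials $\mathfrak m$. The degree counts $J_n$ twice, and $N(\mathfrak m)\ge1$ is the largest $\langle n\rangle$ occurring in $\mathfrak m$.

For $f=\sum f_{\mathfrak m}\mathfrak m$, we call $|f_{\mathfrak m}|^pr_\sigma(\mathfrak m)$ the *weight* of a term. Define
$$\|f\|_\sigma=\sum|f_{\mathfrak m}|^pr_\sigma(\mathfrak m),\qquad\|f\|_\sigma^*=\sum|f_{\mathfrak m}|^pr_\sigma(\mathfrak m)N(\mathfrak m)^\kappa,\qquad\|f\|^+_\sigma=\|f\|_\sigma+\varrho^2\|f\|_\sigma^*.$$
Both $\|\cdot\|$ and $\|\cdot\|^+$ are subadditive and submultiplicative. Moreover $|f|^p\le\|f\|_\sigma$ on the polydisc where every variable $y$ satisfies $|y|^p\le r_\sigma(y)$.

A series is *reduced* if no monomial contains both $z_n$ and $\bar z_n$. Substituting $z_n\bar z_n=\xi_n+J_n$ reduces a series. This increases no norm, since $|\xi_n|^p+r_\sigma(J_n)\le r_\sigma(z_n)^2$. Here and in Section 4, series are reduced.

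A *vector field* $X$ is a derivation of the algebra of reduced series, so that $XJ_n=\bar z_nXz_n+z_nX\bar z_n$. It is *even* (resp. *odd*) if its coefficients are real and exchanging $z$ with $\bar z$ turns $Xz_n$ into $X\bar z_n$ (resp. $-X\bar z_n$). An even field $F$ defines the equation $\dot z_n=Fz_n$. An odd field $X$ defines the equation $\dot z_n=iXz_n$. For such fields put
$$\mathsf A(X)=\Big(\sum_n\frac{\langle n\rangle^{2\kappa}\|Xz_n\|^2}{A_n^2}\Big)^{\frac12},\qquad\mathsf B(X)=\sum_n\frac{\|XJ_n\|}{\varrho\langle n\rangle^bA_n^2},$$
$$\mathsf C(X)=\Big(\sum_n\frac{\langle n\rangle^{2\kappa}(\|Xz_n\|^*)^2}{A_n^2}\Big)^{\frac12}+\sup_n\frac{\|XJ_n\|^*}{\vartheta_nA_n^2},\qquad|X|_\sigma=\mathsf A+\mathsf B+\varrho^2\mathsf C.$$

The quotient $\|XJ_n\|/(\vartheta_nA_n^2)$ is at most $2\mathsf B$ if $\varrho\langle n\rangle^b\le1$, and at most $C\mathsf A$ otherwise. Hence, for every variable $y$,
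$$\|Xy\|_\sigma^+\le C|X|_\sigma\,r_\sigma(y).\tag{2.1}$$
For the same reason, $|X|$ changes by a bounded factor if $\varrho^2\|\cdot\|^*$ is replaced by $\|\cdot\|^+$ in its definition.

**Lemma 2.1 (Lie Bracket).** *One has $\|Xf\|_{\sigma-\delta}\le C\delta^{-1}|X|_\sigma\|f\|_\sigma$, and likewise for $\|\cdot\|^+$. Moreover*
$$|[X,Y]|_{\sigma-\delta}\le C\delta^{-1}|X|_\sigma|Y|_\sigma.$$

*Proof.* The series $X\mathfrak m$ is a sum of at most $\deg\mathfrak m$ series, each obtained by replacing one variable $y$ by $Xy$. Use (2.1) and $ke^{-\delta k}\le\delta^{-1}$. For the bracket, apply this to $[X,Y]y=X(Yy)-Y(Xy)$. ∎

Lie series are not suitable here, because $1/j!$ has weight only $(j!)^{-p}$. We use Picard iteration.

**Lemma 2.2 (Flow).** *Let $F$ be even, with $\delta^{-1}|F|_\sigma$ sufficiently small. For $|t|\le1$ its flow $\Psi^t$ satisfies*
$$\|f\circ\Psi^t\|_{\sigma-\delta}\le\|f\|_\sigma,\qquad\|y\circ\Psi^t-y\|_{\sigma-\delta}\le\|Fy\|_\sigma,$$
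$$\|f\circ\Psi^t-f\|_{\sigma-\delta}\le C\delta^{-1}|F|_\sigma\|f\|_\sigma,$$
*and likewise for $\|\cdot\|^+$. The pullback of an odd field $Y$ is odd, and $|(\Psi^t)^*Y|_{\sigma-3\delta}\le C|Y|_\sigma$. These bounds hold with the supremum over $t$ taken in each coefficient.*

*Proof.* Include $t$ in the supremum defining the size of a coefficient; then $\int_0^t$ increases no norm. Regard the $J_n$ as independent variables and solve
$$g_y=\int_0^t(Fy)(\cdot+g)\,dt'$$
in the ball $\|g_y\|^+_{\sigma-\delta}\le C|F|_\sigma r_{\sigma-\delta}(y)$, where $C|F|_\sigma\le\delta/2$.

Substituting $y+g_y$ for each $y$ multiplies the weight of a monomial by at most $(1+\delta/2)^{\deg}$. By telescoping,
$$\|f(\cdot+g)-f(\cdot+g')\|_{\sigma-\delta}\le2\delta^{-1}\|f\|_\sigma\sup_y\frac{\|g_y-g'_y\|^+_{\sigma-\delta}}{r_{\sigma-\delta}(y)},$$
and the same holds for $\|\cdot\|^+$. By (2.1) the map is a contraction, and the first three bounds follow.

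The field is tangent to the manifold $z_n\bar z_n-J_n=\xi_n$, so the flow preserves it and we may reduce. The flow has real coefficients and commutes with the exchange of $z$ and $\bar z$. Finally,
$$((\Psi^t)^*Y)y=\big(Yy+Y(y\circ\Psi^{-t}-y)\big)\circ\Psi^t,$$
which is estimated by Lemma 2.1 and the bounds just proved. ∎

## 3. Smoothing Normal Form

Put $c_0=w_0$ for (1.1) and $c_0=2$ for (1.2). Multiplying $q$ by $e^{-i\epsilon c_0\mathcal Mt}$ gives
$$\dot q_n=i\lambda_nq_n+i\mathcal N_n(q),\qquad\mathcal N_n(q)=\epsilon\sum_{n_1-n_2+n_3=n}c_{\mathbf n}\,q_{n_1}\bar q_{n_2}q_{n_3}.\tag{3.1}$$

- For (1.1), $c_{\mathbf n}=w_d\mathbf 1_{d\ne0}$ with $d=n_1-n_2$. A term is called *far* if $|d|\ge|n|/10$.
- For (1.2), $c_{\mathbf n}=1$ if $n_1,n_3\ne n$, $c_{\mathbf n}=-1$ if $n_1=n_3=n$, and $c_{\mathbf n}=0$ otherwise. Every term is called far.

In this section series involve only $z$ and $\bar z$, they are not reduced, and $\mathcal O=\{|V_n|\le2\}$. A monomial $\mathfrak m=z^k\bar z^{k'}$ in an $n$-th component satisfies $\sum(k_j-k_j')=1$ and $\sum(k_j-k'_j)j=n$. Define
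$$\tau(\mathfrak m)=\sum_j(k_j-k'_j)j^{2\nu},\qquad\Omega=\tau(\mathfrak m)-n^{2\nu},\qquad\Lambda=\max\{|\Omega|,\,8(\deg\mathfrak m)^4\},$$
$$[f]^{x,y}_{\sigma}=A_n^{-1}\sum_{\mathfrak m}|f_{\mathfrak m}|^pr_\sigma(\mathfrak m)\,\Lambda^x\max\Big\{1,\frac{N(\mathfrak m)}{\langle n\rangle}\Big\}^y.$$

**Proposition 3.1.** *For small $\epsilon$ there are series $\phi_n$ and $G_n$ with real coefficients such that $\Phi(z)=z+\phi(z)$ maps solutions of $\dot z_n=i\lambda_nz_n+iG_n(z)$ with $|z_n|^p\le eA_n$ to solutions of (3.1). With $\Gamma_n=[G_n]_1^{0,0}$ and an absolute constant $C_0$,*
$$[\phi_n]_2^{0,0}+\Gamma_n\le C\epsilon^p\langle n\rangle^{-\frac12+17\theta},\qquad[G_n]_1^{0,1/6}\le C\epsilon^p,\tag{3.2}$$
$$\sum_{M\le|n|<2M}\Gamma_n\le C\epsilon^pM^{C_0\theta}\qquad(M\ge1).\tag{3.3}$$

*Proof.* **Step 1. The formal solution.** Let $\mathcal D_\lambda=\sum\lambda_j(z_j\partial_{z_j}-\bar z_j\partial_{\bar z_j})$. Let $G=\sum(G_j\partial_{z_j}-\bar G_j\partial_{\bar z_j})$, where the bar on a series exchanges $z$ and $\bar z$. We must solve
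$$(\mathcal D_\lambda-\lambda_n)\phi_n+G_n=B_n:=\mathcal N_n(\Phi)-G\phi_n.\tag{3.4}$$

Call a monomial *resonant* if $|\Omega|\le8\deg^4$. The operator $\mathcal D_\lambda-\lambda_n$ multiplies a monomial by a number within $4\deg$ of $\Omega$. On non-resonant monomials this number has modulus at least $\Lambda/2$. Let $L_n$ be the inverse operator on those monomials, and zero on the resonant ones. Define $\phi_n=L_nB_n$, and let $G_n$ be the resonant part of $B_n$. This determines both series degree by degree.

**Step 2. Convergence and decay.** Consider a term of $\mathcal N_n(\Phi)$ formed from monomials of $\Phi_{n_1},\Phi_{n_2},\Phi_{n_3}$. With the obvious notation,
$$\Omega=\Omega(\mathbf n)+\Omega_1-\Omega_2+\Omega_3,\qquad\Omega(\mathbf n)=n_1^{2\nu}-n_2^{2\nu}+n_3^{2\nu}-n^{2\nu}.$$
Hence $\langle\Omega(\mathbf n)\rangle\le\Lambda\Lambda_1\Lambda_2\Lambda_3$. With the sums $S_n^{x,y}$ of Lemma 5.1, this gives
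$$[\mathcal N_n(\Phi)]^{-x,y}\le\epsilon^pS_n^{x,y}\sup_j\big([\Phi_j]^{x,y}\big)^3.\tag{3.5}$$

A term of $G\phi_n$ comes from a monomial of $\phi_n$, with data $\Omega_1,\Lambda_1$, by replacing one variable by a resonant monomial, with data $\Omega_2,\Lambda_2$. There are at most $\Lambda_1^{1/4}$ variables to replace, and $L_n$ contributes the factor $2\Lambda_1^{-p}$. Since $\Omega=\Omega_1\pm\Omega_2$ and the degree does not decrease, we have $\Lambda\ge\Lambda_2\ge|\Omega_2|$ and $\Lambda\ge\Lambda_1/2$. Therefore
$$[G\phi_n]^{-x,y}\le C[B_n]^{-x,y}\sup_j[B_j]^{-x,y}\qquad(0\le x\le\tfrac15),\tag{3.6}$$
$$[G\phi_n]^{-x,0}\le C2^x[B_n]^{-x,0}\sup_j[G_j]^{0,0}\qquad(x\ge0).\tag{3.7}$$

Take $(x,y)=(10\theta,0)$ or $(\frac15,\frac16)$, and set $\beta=\sup_n[B_n]_3^{-x,y}$. Then $[\phi_n]_3^{p-x,y}\le2\beta$, and $x\le p-x$. By (3.5), (3.6) and Lemma 5.1,
$$\beta\le C\epsilon^p(1+\beta)^3+C\beta^2.$$
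This also holds with the right side truncated at any degree and the left side at the next one. Induction gives $\beta\le C\epsilon^p$.

In particular $[\Phi_n]_3^{x_*,0}\le C$ for $x_*=p-10\theta$. Applying (3.5) and Lemma 5.1 again,
$$[\mathcal N_n(\Phi)]_3^{-x_*,0}\le C\epsilon^p\langle n\rangle^{-\frac12+17\theta},\qquad[\mathcal N_n^{\rm far}(\Phi)]_3^{-x_*,0}\le C\epsilon^p\langle n\rangle^{-1+28\theta},\tag{3.8}$$
$$[\mathcal N_n(\Phi)]_3^{-1/5,1/6}\le C\epsilon^p.\tag{3.9}$$
Here $\mathcal N^{\rm far}$ stands for any collection of far terms.

On resonant monomials $\Lambda=8\deg^4$, so $[G_n]^{0,y}_{\sigma-1}\le C_x[B_n]_\sigma^{-x,y}$. Thus $[G_n]_2^{0,1/6}\le C\epsilon^p$. Now (3.7) can be absorbed in (3.4), and
$$[B_n]_2^{-x,0}\le2[\mathcal N_n(\Phi)]_2^{-x,0}\qquad\text{for }x=x_*\text{ and }x=1+1/\theta.$$
The first choice proves (3.2). The second gives $\Gamma_n\le C[\mathcal N_n(\Phi)]_2^{-1-1/\theta,0}$.

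The series $\phi_n$, $G_n$, $G\phi_n$ and $\mathcal N_n(\Phi)$ converge absolutely for $|z_j|^p\le eA_j$. For the last one, use $\sum a_j^2<\infty$ and $\sum|w_d|<\infty$ in (1.1), and $\sum a_j<\infty$ in (1.2). The chain rule may therefore be integrated in time monomial by monomial and summed. Hence (3.4) maps solutions to solutions.

**Step 3. Proof of (3.3).** Fix $\sigma=2$, let $M\ge16$ and $M\le|n|<2M$, and put $T=M^\theta$. Write $\lesssim$ for inequality up to a factor $CM^{O(\theta)}$, with an absolute constant in the exponent.

By (3.9), the monomials with $\Lambda>T$ or $N>M^7$ contribute at most $C\epsilon^p/M$ to $\Gamma_n$. By (3.8), the far terms contribute $\lesssim\epsilon^p/M$. This finishes the proof for (1.2).

For (1.1) it remains to consider
$$\sum_{0<|d|\le M/4}W_d\,\Phi_{n-d},\qquad W_d=\epsilon w_d\sum_j\Phi_{j+d}\bar\Phi_j.$$
We keep only monomials with $\Lambda\le T$ and $N\le M^7$. We must show that their total weight, divided by $A_n$ and summed over $n$, is $\lesssim\epsilon^p$.

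The relevant monomials of $W_d$ have degree at most $T$ and $N\le M^7$. This forces $|j|,|j+d|\le M^8$, so their total weight satisfies
$$\sum_d\|W_d\|\le C\epsilon^p\sum_{0<|d|\le M}|d|^{-1+2\theta}\sum_{|j|\le M^8}\langle j\rangle^{-1+4\theta}\lesssim\epsilon^p.\tag{3.10}$$
It therefore suffices to fix the monomials taken from the factors $W$, and to show that the remaining sum over $n$ is $\lesssim1$.

With $n'=n-d$, write
$$\Phi_{n'}=z_{n'}+L_{n'}\mathcal N^{\rm far}_{n'}(\Phi)+L_{n'}E_{n'}+L_{n'}\sum_{0<|d'|\le M/4}W_{d'}z_{n'-d'},$$
where
$$E_{n'}=\sum_{0<|d'|\le M/4}W_{d'}\phi_{n'-d'}-G\phi_{n'}.$$
The numbers $A_n$, $A_{n'}$ and $A_{n'-d'}$ are comparable. Let $\mathfrak w$ be a monomial of $W_d$, and put $\Omega_{\mathfrak w}(n)=\tau(\mathfrak w)-2dn+d^2$.

**Case 1: the term $z_{n'}$.** Here $\Omega=\Omega_{\mathfrak w}(n)$, and $|\Omega|\le T$ holds for only $O(T)$ values of $n$.

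**Case 2: the far term.** By (3.8) its weight is $\lesssim A_n/M$, and there are $O(M)$ values of $n$.

**Case 3: the term $E_{n'}$.** By (3.2), (3.10) and $\deg\le T$, the relevant part of $E_{n'}$ has weight $\lesssim A_nM^{-1/2}$. Since $|\Omega|\le T$, the operator $L_{n'}$ contributes a factor $\lesssim\langle\Omega_{\mathfrak w}(n)\rangle^{-p}$. Finally, $\sum_n\langle\Omega_{\mathfrak w}(n)\rangle^{-p}\le CM^{1-p}\lesssim M^{1/2}$.

**Case 4: the last term, with $d+d'\ne0$.** Let $\mathfrak w'$ be a monomial of $W_{d'}$. Then
$$\Omega=\tau(\mathfrak w)+\tau(\mathfrak w')-2(d+d')n+(d+d')^2.$$
Again only $O(T)$ values of $n$ occur, and $L_{n'}$ is bounded.

**Case 5: the last term, with $d'=-d$.** Now $\Omega=\tau(\mathfrak w)+\tau(\mathfrak w')$ does not depend on $n$, and we need a cancellation. Pair $(d,\mathfrak w,\mathfrak w')$ with $(-d,\mathfrak w',\mathfrak w)$. Both produce $\mathfrak w\mathfrak w'z_n$ with the same two coefficients from $W$, multiplied by $\chi'$ and $\chi''$ respectively. Here $\chi'$ is the factor by which $L_{n-d}$ multiplies $\mathfrak w'z_n$, and $\chi''$ is the factor by which $L_{n+d}$ multiplies $\mathfrak wz_n$. The corresponding integers are
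$$\Omega'=\tau(\mathfrak w')+2dn-d^2,\qquad\Omega''=\tau(\mathfrak w)-2dn-d^2,\qquad\Omega'+\Omega''=\Omega-2d^2.$$

Either $\chi'=0$ and $|\Omega'|\le T$, or $1/\chi'=\Omega'+O(T)$ and $|\chi'|\le2/|\Omega'|$. The same alternative holds for $\chi''$. In all cases,
$$|\chi'+\chi''|\le C\min\Big\{1,\frac{Td^2}{\langle\Omega'\rangle\langle\Omega''\rangle}\Big\}.$$
Write $|\Omega'|=2|d||n-t'|$ and $|\Omega''|=2|d||n-t''|$. At most four values of $n$ lie at distance less than $1$ from $t'$ or $t''$. By Cauchy–Schwarz for the other values,
$$\sum_n|\chi'+\chi''|^p\le C+CT^pM^{1-2p}\lesssim1.$$

This proves (3.3) for $M\ge16$. For smaller $M$ it follows from (3.2). ∎

## 4. KAM iteration

### 4.1 Derivation of homological equations

Consider an odd field $\mathcal D_\omega+R$. A monomial whose $z,\bar z$ part is $z^k\bar z^{k'}$ has *harmonic*
$$\ell=k-k'-e_n,\qquad\ell=k-k'+e_n,\qquad\text{or}\qquad\ell=k-k',$$
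according as it occurs in $Rz_n$, $R\bar z_n$ or $RJ_n$. Note that $|\ell|:=\sum|\ell_j|\le\deg+1$. The part $R^{(\ell)}$ of harmonic $\ell$ satisfies $[\mathcal D_\omega,R^{(\ell)}]=(\ell\cdot\omega)R^{(\ell)}$.

Given a symmetric set of nonzero harmonics, called resonant, split
$$R=Z+R^{\rm res}+R^{\rm nr},\qquad Z=R^{(0)}.$$
Because $R$ is odd, $Zz_n=z_nh_n(J)$ and $Z\bar z_n=-\bar z_nh_n(J)$. Thus $ZJ_n=0$; this is where reversibility is used. The even field
$$F=\sum_{\ell\ne0\text{ non-resonant}}\frac{R^{(\ell)}}{\ell\cdot\omega}$$
solves the homological equation $[\mathcal D_\omega,F]=R^{\rm nr}$. Its time-one map $\Psi$ gives
$$\Psi^*(\mathcal D_\omega+R)=\mathcal D_\omega+Z+R^{\rm res}+R^\sharp,\qquad R^\sharp=\int_0^1(\Psi^t)^*\big[F,\,R-(1-t)R^{\rm nr}\big]dt.\tag{4.1}$$

### 4.2 The new norm

After each step we move $\xi$ and decrease $\varrho$. Primes denote the norms attached to the new data.

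**Lemma 4.1.** *Let $\delta\le\frac12$ and $\varrho^2\le\varrho'\le\varrho$. Let $\xi'=\xi+\Delta$, where $|\Delta_n|^p\le\delta A_n^2\vartheta_n$. Re-expand all series by $J=J'+\Delta$. Then $\|f\|'_{\sigma-\delta}\le\|f\|_\sigma$, and with the same loss in $\sigma$,*
$$\mathsf A'\le\mathsf A,\qquad\mathsf B'\le\frac\varrho{\varrho'}\,\mathsf B,\qquad\varrho'^2\,\mathsf C'\le\frac{\varrho'}\varrho\,\varrho^2\,\mathsf C.\tag{4.2}$$
*If $Z$ is odd and of harmonic zero, then $|h_n(\Delta)|^p\le|Z|_\sigma$. Moreover $\widetilde Z=Z-\mathcal D_{h(\Delta)}$ satisfies*
$$|\widetilde Z|'_{\sigma-2\delta}\le C\delta^{-1}\frac{\varrho'}\varrho|Z|_\sigma.\tag{4.3}$$

*Proof.* We have $r'_{\sigma-\delta}(J_n')+|\Delta_n|^p\le r_\sigma(J_n)$. So re-expansion increases neither $\|\cdot\|$ nor $\|\cdot\|^*$, and $|h_n(\Delta)|^p\le\|h_n\|_\sigma\le|Z|_\sigma$. Together with $\vartheta_n/\vartheta_n'\le\varrho/\varrho'$, this gives (4.2).

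For (4.3), note that $\mathsf B'(\widetilde Z)=0$ and that $\mathsf C'$ is covered by (4.2). To estimate $\mathsf A'$, split the monomials of $Z$ into two classes.

If $\varrho N^b\le1$, then $\vartheta_j'=(\varrho'/\varrho)\vartheta_j$ for every index $j$ in the monomial. Each term that it produces in $\widetilde Z$ retains a factor $J'_j$. Its weight is therefore multiplied by at most $\deg\cdot\varrho'/\varrho$, and the degree is absorbed by a further loss of $\delta$.

If $\varrho N^b>1$, then $N^\kappa>\varrho^{-3}$. These monomials contribute at most $\varrho^3\mathsf C(Z)\le\varrho|Z|\le(\varrho'/\varrho)|Z|$. ∎

### 4.3 KAM Iteration

Fix $\theta$ so small that $(C_0+17)\theta<b$. The iteration parameters are:

- $\gamma_0\in[\epsilon^{1/3},2\epsilon^{1/3})$ is a power of $2$, and $\gamma_{s+1}$ is the largest power of $2$ not exceeding $\gamma_s^{1+\theta/4}$;
- $\eta_s=\gamma_{s+1}/\gamma_s$, so that $\frac12\gamma_s^{\theta/4}\le\eta_s\le\gamma_s^{\theta/4}$;
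- $\varrho_s=\gamma_s^{1/2}$ and $\epsilon_s=\gamma_s^{(1-\theta)/2}$;
- $\delta_s=\frac1{100}(s+1)^{-2}$, $\sigma_0=1$ and $\sigma_{s+1}=\sigma_s-6\delta_s$.

For small $\epsilon$, every factor $C\delta_s^{-1}$ below is at most $\eta_s^{-\theta/4}$, uniformly in $s$.

A *cube of generation $s$* is a product, over $n\in\mathbb Z$, of dyadic subintervals of $[0,1]$ of length $\gamma_s$. Conditionally on its cube $Q$, the potential $V$ is uniformly distributed in $Q$. Let $\mathcal O(Q)$ and $\frac12\mathcal O(Q)$ be the concentric complex polydiscs of radii $2\gamma_s$ and $\gamma_s$.

Fix the datum $q^0$. We follow it through the changes of variables, and center each step at its current position $\zeta^s(V)$.

**Lemma 4.2.** *Let $Q$ be a cube of generation $s$. Suppose that on $\mathcal O(Q)$ we have real frequencies $\omega^s$, a point $(\zeta^s,\bar\zeta^s)$ and an odd field $R_s$ such that:*

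*(a) $\|\partial_V\omega^s-\mathrm{Id}\|_{\ell^\infty\to\ell^\infty}\le\sum_{j<s}\eta_j$ on $\frac12\mathcal O(Q)$;*

*(b) $|\zeta^s_n|,|\bar\zeta^s_n|\le(\frac1{20}+\sum_{j<s}\eta_j)a_n$;*

*(c) $|R_s|_{\sigma_s}\le\epsilon_s$, in the norm with scale $\varrho_s$ and center $\xi^s_n=\zeta^s_n\bar\zeta_n^s$.*

*Then, with conditional probability at least $1-\eta_s^{\theta/4}$, the cube $Q'\subset Q$ of generation $s+1$ containing $V$ has the following property. On $\mathcal O(Q')$ there is an even field $F_s$, with $|F_s|_{\sigma_s}\le C\eta_s^{3/2}$, whose time-one map $\Psi_s$ satisfies*
$$\Psi_s^*(\mathcal D_{\omega^s}+R_s)=\mathcal D_{\omega^{s+1}}+R_{s+1},\qquad\Psi_s(\zeta^{s+1})=\zeta^s,\qquad|\omega_n^{s+1}-\omega_n^s|\le\gamma_s^{1+\theta},$$
*and (a)–(c) hold for $s+1$.*

*Proof.* Drop the index $s$, and let $V'$ be the center of $Q'$. Note that $\mathcal O(Q')\subset\frac12\mathcal O(Q)$. Call $\ell\ne0$ resonant if
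$$|\ell\cdot\omega(V')|\le6|\ell|\gamma_{s+1}.$$
By (a), $\ell\cdot\omega$ differs from $\ell\cdot\omega(V')$ by at most $3|\ell|\gamma_{s+1}$ on $\mathcal O(Q')$.

*The non-resonant part.* The divisors of $F$ have modulus at least $\gamma_{s+1}$. Hence
$$|F|_\sigma\le\gamma_{s+1}^{-p}\epsilon_s\le\gamma_s^{\theta/2}\eta^{-1/2}\le C\eta^{3/2}.$$
Lemmas 2.1 and 2.2 give
$$|R^\sharp|_{\sigma-4\delta}\le C\delta^{-1}\eta^{3/2}\epsilon_s.\tag{4.4}$$

*The resonant part.* If $\ell$ is resonant, then $|\ell\cdot\omega(V)|\le9|\ell|\gamma_{s+1}$. By Lemma 5.2 this has conditional probability at most $36|\ell|\eta$.

The weights of the terms of $R$ are computed with suprema over $\mathcal O(Q)$, so they do not depend on $Q'$. Use $|\ell|\le\deg+1$ and decrease $\sigma$ by $\delta$. Minkowski's inequality in $L^2(\mathbb P(\cdot\,|Q))$, and linearity of the expectation, give respectively
$$\mathbb E\|R^{\rm res}z_n\|_{\sigma-\delta}^2\le C\delta^{-1}\eta\,\|Rz_n\|_\sigma^2,\qquad\mathbb E\|R^{\rm res}J_n\|_{\sigma-\delta}\le C\delta^{-1}\eta\,\|RJ_n\|_\sigma.$$
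Sum over $n$ and apply Markov's inequality. Outside an event of conditional probability $\eta^{\theta/4}$,
$$\mathsf A(R^{\rm res})+\eta^{-1/2}\mathsf B(R^{\rm res})\le C\delta^{-1}\eta^{\frac12-\frac\theta4}\epsilon_s.\tag{4.5}$$
Keep only the cubes $Q'$ for which (4.5) holds.

*Recentering.* Put $\zeta^{s+1}=\Psi^{-1}(\zeta^s)$ and $\Delta=\xi^{s+1}-\xi^s$. The point $\zeta^s$ has $J=0$. Lemma 2.2 therefore gives
$$|\zeta_n^{s+1}-\zeta_n^s|\le\eta a_n,\qquad|\Delta_n|^p\le C|F|A_n^2\vartheta_n\le\delta A_n^2\vartheta_n,$$
and the first bound also holds for $\bar\zeta$. This proves (b) and allows us to use Lemma 4.1, with $\varrho'/\varrho=\eta^{1/2}$. Define
$$\omega^{s+1}=\omega^s+h(\Delta),\qquad R_{s+1}=\widetilde Z+R^{\rm res}+R^\sharp.$$

By (4.2)–(4.5),
$$|R_{s+1}|'_{\sigma_{s+1}}\le C\delta^{-1}\big(\eta^{\frac12}+\eta^{\frac12-\frac\theta4}+\eta\big)\epsilon_s\le\eta^{\frac12-\frac\theta2}\epsilon_s=\epsilon_{s+1}.$$
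Finally $|h_n(\Delta)|\le\epsilon_s^{1/p}\le\gamma_s^{1+\theta}$. By Cauchy's estimate, the derivative of $h(\Delta)$ on $\frac12\mathcal O(Q')$ has norm at most $\gamma_s^{1+\theta}/\gamma_{s+1}\le\eta$. This proves (a). ∎

### 4.4 Convergence

*The initial step.* Take $\omega^0=\lambda$, $R_0=G$ and $\zeta^0=\Phi^{-1}(q^0)$. By (3.2) and the contraction principle, $\zeta^0$ exists and satisfies (b). Hölder's inequality and (3.2) give
$$\big(\langle n\rangle^\kappa A_n^{-1}\|G_n\|_1^*\big)^2\le C\langle n\rangle^{4\kappa}\Gamma_n^{2-12\kappa}\epsilon^{12\kappa p}\le C\epsilon^p\,\Gamma_n\langle n\rangle^{-\frac1{10}+17\theta}.$$
By (3.3) and the choice of $\theta$, the sum of the right side is at most $C\epsilon^{2p}$. Likewise $\sum\langle n\rangle^{-b}\Gamma_n\le C\epsilon^p$. Hence $|R_0|_1\le C\epsilon^p/\varrho_0\le\epsilon_0$, which is (c).

Thus the iteration continues forever, outside a set of $V$ of probability at most $\sum\eta_s^{\theta/4}\le\epsilon^c$. All objects are obtained from $(q^0,V)$ by countably many arithmetic operations, comparisons, limits and suprema, so they are Borel.

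*The torus.* Fix a real $V$ for which the iteration never stops. Let $\zeta$, $\xi$, $\omega$ be the limits of $\zeta^s$, $\xi^s$, $\omega^s$, and put
$$D_s=\{z:\ |z_n|^p\le r_{\sigma_s}(z_n),\ \ ||z_n|^2-\xi_n^s|^p\le r_{\sigma_s}(J_n)\ \ \forall n\},$$
with the radii of step $s$. These sets are closed and rotation invariant, and $\zeta^s\in D_s$. By Lemmas 2.2 and 4.1, $D_{s+1}\subset D_s$ and $\Psi_s(D_{s+1})\subset D_s$. Hence $\mathcal T=\{|z_n|=|\zeta_n|\}$ lies in every $D_s$.

Write $\Psi_0\circ\dots\circ\Psi_{s-1}=\mathrm{id}+u^s$, so that
$$u^{s+1}_n=u^s_n\circ\Psi_s+(z_n\circ\Psi_s-z_n).$$
The same two lemmas give, by induction and in the norm of step $s+1$,
$$\|u_n^{s+1}-u_n^s\|\le C\delta_s^{-1}|F_s|A_n\langle n\rangle^{-\kappa}\le\eta_sA_n\langle n\rangle^{-\kappa}.\tag{4.6}$$

Substitute the constant $\xi-\xi^s$ for $J$ in $u^s$. This gives a series in $z,\bar z$ that agrees with $u^s$ on $\mathcal T$. By (4.6), these series converge to a holomorphic map $\hat u$ on $\{|z_n|,|\bar z_n|\le a_n\}$, with $|\hat u_n|\le\epsilon^ca_n\langle n\rangle^{-2\kappa}$.

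Put $U=\Phi\circ(\mathrm{id}+\hat u)$. By (3.2), and after decreasing $c$, it satisfies the bound in Theorem 1.2. By Cauchy's estimate, $U-\mathrm{id}$ is a contraction on $\mathcal T$ in the norm $\sup|z_n|/a_n$, so $U$ is injective. The series converge uniformly, so $U$ is continuous into $\mathfrak H$.

*The solution.* Let $z^s(t)$ solve the equation defined by $\mathcal D_{\omega^s}+R_s$, with $z^s(0)=\zeta^s$. The linear part only rotates $z$. By (2.1), each component of $R_s$ is at most $C\gamma_s$ times the corresponding radius of $D_s$. Therefore $z^s(t)$ exists and stays in $D_s$ for $|t|\le(C\gamma_s)^{-1}$, and
$$|z^s_n(t)-e^{i\omega_n^st}\zeta_n^s|\le C|t|\gamma_sa_n.$$
By uniqueness, the solution of (3.1) issued from $q^0$ equals $\Phi\big(z^s(t)+u^s(z^s(t))\big)$ for these times.

Fix $t$ and let $s\to\infty$. By (4.6), $u^s-u^j$ is uniformly small on $D_s$ when $s\ge j$ and $j$ is large. Also $u^j$ is continuous on $D_j$ under coordinatewise convergence. It follows that $q(t)=U(e^{i\omega t}\zeta)$ for all $t$.

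### 4.5 Proof of Theorems 1.1 and 1.2

*Proof of Theorem 1.2.* All the transformations commute with $z\mapsto e^{i\varphi}z$. Undoing the gauge change of Section 3 therefore only adds $\epsilon c_0\mathcal M(q^0)$ to each frequency. This constant does not depend on $V$.

It remains to check rational independence. Fix $\ell\ne0$ and a real number $e$. Since $|\omega_n-\omega_n^s|\le\gamma_{s+1}$, Lemma 5.2 bounds the probability that $\ell\cdot\omega=e$ by $4|\ell|\eta_s$, for every $s$. This probability is thus zero, and there are only countably many $\ell$. ∎

*Proof of Theorem 1.1.* Let $\mathcal B_L=\{|q_n|\le L\langle n\rangle^{-\nu+\theta}\ \forall n\}$. By independence,
$$\mu_0(\mathcal B_L)\ge\prod_n\big(1-e^{-L^2\langle n\rangle^{2\theta}}\big)>0.$$
Dividing $q$ by $L$ replaces $\epsilon$ by $\epsilon L^2$. So Theorem 1.2 applies to $\mathcal B_L$ whenever $\epsilon L^2<\epsilon_*$. Let $\mathcal G$ be the union of the resulting sets of KAM data over all such rational $L$. By Fubini's theorem,
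$$\mathbb E\,\mu_0(\mathcal B_L\setminus\mathcal G)\le(\epsilon L^2)^c\mu_0(\mathcal B_L).\tag{4.7}$$

(1) By (4.7), the probability that $\mu_0(\mathcal B_L\cap\mathcal G)=0$ is at most $(\epsilon L^2)^c$. For small $L$, the density of $\mu$ is positive on $\mathcal B_L$. Let $L\to0$.

(2) Take $L$ close to $|\ln\epsilon|$. Then $\mu_0(\mathcal B_L)\ge1-\epsilon$. Also $\mu\le C\mu_0$, uniformly in $V$ and $\epsilon\le1$. The claim follows from (4.7) and Markov's inequality, after decreasing $c$.

(3) Let $q'=(q_n)_{|n|\ge2}$, and let $\mu_0'$ be its Gaussian law. Given $q'$, the pair $(\mathcal M,\mathcal P)$ is a translate of $(I_{-1}+I_0+I_1,\ I_1-I_{-1})$, so it has a density under $\mu_0$. Consequently, for almost every value of $(\mathcal M,\mathcal P)$, the conditioned measure $\tilde\mu$ gives $q'$ a law that is absolutely continuous with respect to $\mu_0'$.

By (1.3), on each torus $\mathcal E$ the modulus $|q_n|$ is confined to an interval of length $O(\langle n\rangle^{-\nu-1/40})$. The Gaussian probability of this event tends to $0$ as $|n|\to\infty$. Hence $\tilde\mu(\mathcal E)=0$ for every torus $\mathcal E$.

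Suppose that $\tilde\mu(\mathcal G)>0$; the values of $(\mathcal M,\mathcal P)$ for which this holds have probability at least $\mu(\mathcal G)$. For each $O$ in a countable base of open sets of $\mathfrak H$, the data whose orbit meets $O$ form an open invariant set.

If all these sets had measure $0$ or $1$, almost every orbit would meet every $O$ with $\tilde\mu(O)>0$. Its closure would then contain the support of $\tilde\mu$. Choosing such an orbit with datum in $\mathcal G$ gives $\tilde\mu(\mathcal E)=1$ for some torus, a contradiction. ∎

## 5. Appendix

With $c_{\mathbf n}$ and $\Omega(\mathbf n)$ as in Section 3, let $N(\mathbf n)=\max\{\langle n\rangle,\langle n_1\rangle,\langle n_2\rangle,\langle n_3\rangle\}$ and
$$S_n^{x,y}=\sum_{n_1-n_2+n_3=n}|c_{\mathbf n}|^p\,\frac{A_{n_1}A_{n_2}A_{n_3}}{A_n}\,\langle\Omega(\mathbf n)\rangle^{-x}\Big(\frac{N(\mathbf n)}{\langle n\rangle}\Big)^y.$$

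**Lemma 5.1.** *Let $0\le y\le\frac16$ and $y+10\theta\le x\le\frac12$. Then $S_n^{x,y}\le C$ and $S_n^{x,0}\le C\langle n\rangle^{6\theta-x}$. The far terms contribute at most $C\langle n\rangle^{6\theta-2x}$ to $S_n^{x,0}$.*

*Proof.* **Equation (1.1).** Since $\langle n\rangle\le3\max_i\langle n_i\rangle$ and $\alpha p\ge\frac12-2\theta$, we may replace $A_j$ by $\langle j\rangle^{-1/2+2\theta}$. We have
$$|c_{\mathbf n}|^p\le|d|^{-1+2\theta},\qquad n_3=n-d,\qquad\Omega(\mathbf n)=2d(n_1-n)=2d(n_2-n_3).$$

The terms with $n_1=n$ contribute at most
$$C\sum_{d\ne0}|d|^{-1+2\theta}\langle n-d\rangle^{-1+4\theta}\Big(1+\frac{|d|}{\langle n\rangle}\Big)^y\le C\langle n\rangle^{-1+6\theta},$$
which is acceptable in all three estimates.

For the other terms $N(\mathbf n)\le2\langle n\rangle|\Omega(\mathbf n)|$. Replacing $x$ by $x-y$, we may assume $y=0$. Fix $d$ and use $2A_{n_1}A_{n_2}\le A_{n_1}^2+A_{n_2}^2$. Summing over $n_1$ gives
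$$C|d|^{-1+2\theta-x}\Big(\frac{\langle n\rangle}{\langle n_3\rangle}\Big)^{\frac12-2\theta}\big(\langle n\rangle^{4\theta-x}+\langle n_3\rangle^{4\theta-x}\big).$$

It remains to sum over $d$.

- If $|d|<|n|/10$, then $\langle n_3\rangle\sim\langle n\rangle$, and the sum is at most $C\langle n\rangle^{4\theta-x}$.
- The far terms with $\langle n_3\rangle\le2\langle n\rangle$ have $|d|\sim\langle n\rangle$. They give at most
$$C\langle n\rangle^{-\frac12-x}\sum_{\langle n_3\rangle\le2\langle n\rangle}\langle n_3\rangle^{-\frac12+6\theta-x}\le C\langle n\rangle^{6\theta-2x}.$$
- The remaining terms give at most $C\langle n\rangle^{4\theta-x}\sum_{|d|\ge\langle n\rangle}|d|^{-1+2\theta-x}\le C\langle n\rangle^{6\theta-2x}$.

**Equation (1.2).** Now $A_j\le C\langle j\rangle^{-1+3\theta}$, and the term $n_1=n_3=n$ equals $A_n^2$. For the other terms use the identity (see [19])
$$\Omega(\mathbf n)=-(n-n_1)(n-n_3)\big(n_1^2+n_2^2+n_3^2+n^2+2(n_1+n_3)^2\big).$$
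It gives $|\Omega(\mathbf n)|\ge N(\mathbf n)^2$. The amplitude of the largest $n_i$ is at most $CA_n$. Summing over the other two indices, the terms with $N(\mathbf n)\sim L$ contribute at most $CL^{6\theta-2x}(L/\langle n\rangle)^y$. The sum over dyadic $L\gtrsim\langle n\rangle$ is at most $C\langle n\rangle^{6\theta-2x}$. ∎

**Lemma 5.2.** *Let $V$ be uniform in a cube of side $\gamma$, on which $\|\partial_V\omega-\mathrm{Id}\|_{\ell^\infty\to\ell^\infty}\le\frac12$. For every finitely supported integer vector $\ell\ne0$, every $e\in\mathbb R$ and every $t>0$,*
$$\mathbb P\big(|\ell\cdot\omega(V)-e|\le t\big)\le4t/\gamma.$$

*Proof.* Fix the coordinates outside $\operatorname{supp}\ell$, and let $D\le|\ell|$ be the number of remaining ones. Along $v=(\operatorname{sign}\ell_n)_n$, the derivative of $\ell\cdot\omega$ is at least $|\ell|/2$. Each line $V+\tau v$ therefore meets the set in a $\tau$-interval of length at most $4t/|\ell|$. These lines enter the cube through $D$ faces, each of area $\gamma^{D-1}$. So the set has volume at most $4t\gamma^{D-1}$. ∎
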